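# Sharp genus bounds and a structure theorem for points of bounded degree on curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a curve of genus $g$ over a number field has infinitely many points of degree $d$ that are not pulled back along a map of degree at least $2$. We prove that $g\le d(d-1)/2+1$. If $g>\lfloor d^2/4\rfloor+1$, then all but finitely many of these points come from the construction of Debarre and Fahlaoui on the symmetric square of an elliptic curve. If $g\ge 18d^{3/2}$, then all but finitely many are cut out by ample divisors $H$ with $H^2<d^2/g$, moving in an abelian family on a surface. As an application we classify the curves that have infinitely many points of degree at most $6$ over some number field.

## 1. Introduction

Let $k\subset\mathbb C$ be a number field. Unless stated otherwise, curves are smooth, projective and geometrically integral. Write $\min\delta(X/k)$ for the least $d$ such that $X$ has infinitely many closed points of degree $d$.

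### Previous results

Which curves have infinitely many points of degree $d$, and where do the points come from? Vojta [Vo], Song–Tucker [ST] and Levin [Le] gave finiteness criteria in terms of the genus and of auxiliary maps to other curves. Harris–Silverman [HS] and Abramovich–Harris [AH] showed that for $d\le3$ such a curve has, over $\bar k$, a map of degree at most $d$ to $\mathbb P^1$ or to an elliptic curve.

Debarre and Fahlaoui [DF] found another source of points. Let $E$ be an elliptic curve. For $t\in E$, let $H_t\subset \operatorname{Sym}^2E$ be the curve of divisors containing $t$. We call $Y$ a *Debarre–Fahlaoui (DF) curve of degree $d$* if there is a morphism $\iota:Y\to\operatorname{Sym}^2E$, birational onto its image, with $\deg\iota^*H_t=d$. If $E(k)$ is infinite, the divisors $\iota^*H_t$ give infinitely many points of degree at most $d$.

The image of $\iota$ has numerical class $(d+m)H-m\mathfrak f$, where $\mathfrak f$ is a fibre of the sum map and $d+m$ is the degree of $Y\to E$. The diagonal has class $4H-2\mathfrak f$, so

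$$2\le\deg(Y\to E)\le 2d\qquad\text{if } g(Y)\ge2. \tag{1}$$

In [KV] the name is reserved for $m\geq1$. For $m\le0$ the curve is a cover of $E$ of degree at most $d$.

The best previous general results are due to Kadets and Vogt [KV]. Let $d=\min\delta(X/k)$, $\mu=\lceil d/2\rceil-1$ and $\varepsilon=3d-1-6\mu$. They prove that either $X$ is a cover as in Corollary B(i) below, or

$$g(X)\le\max\Big(\frac{d(d-1)}2+1,\ 3\mu(\mu-1)+\mu\varepsilon\Big)\sim\frac{3d^2}{4}.$$

Their bound for curves that are not DF curves is also asymptotic to $3d^2/4$. They explain that the genus bound claimed earlier in [AH, Theorem 2] should be regarded as unproved. They obtain the classification over $\bar k$ for $d\le5$ (see also [vS]), and name $d=6$, $g=11$ as the next open case.

### New results

The main theorem treats closed points of all degrees at once.

**Theorem A.** *Let $X$ be a curve over $k$. For all but finitely many closed points $P$ of $X$ there are a finite $k$-morphism of curves $\phi:X\to Y$, possibly an isomorphism, and a closed point $Q$ of $Y$ with $P=\phi^*Q$, such that the following hold for $d=\deg Q$ and $g=g(Y)$.*

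*(a) $g\le d(d-1)/2+1$.*

*(b) If $g>\lfloor d^2/4\rfloor+1$, then $Y$ is a DF curve of degree $d$ for an elliptic curve $E/k$ of positive rank, and $Q=\iota^*H_t$ for some $t\in E(k)$.*

*(c) Suppose that $g>\frac{d^2}{2s}+100sd$ for an integer $s\ge1$. Then there exist, over $k$, a geometrically integral projective surface $S$, a morphism $\iota:Y\to S$ birational onto its image, a nonzero abelian variety $A$ with $A(k)$ dense, and an effective Cartier divisor $\mathcal H\subset A\times S$, with the following properties. The line bundles $H_t=\mathcal O(\mathcal H)|_{t\times S}$ are ample and pairwise non-isomorphic, they satisfy*

$$2\dim A-2\le H_t^2<s,$$

*and $Q=\iota^*(\mathcal H|_{t\times S})$ for some $t\in A(k)$.*

Taking $s=\lceil d^2/g\rceil$ in (c) gives a surface with $H^2<d^2/g$ whenever $g\ge18d^{3/2}$. Conversely, on any such surface a curve in $|mH|$ has $d=mH^2$ and arithmetic genus $d^2/(2H^2)+O(d)$. This matches the leading term in (c).

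**Corollary B.** *Let $d=\min\delta(X/k)$. Then at least one of the following holds.*

*(i) There is a morphism $\phi:X\to Y$ of degree at least $2$ with $d=\deg\phi\cdot\min\delta(Y/k)$.*

*(ii) $X$ is a DF curve of degree $d$ for an elliptic curve of positive rank, and $g(X)\le d(d-1)/2+1$.*

*(iii) $g(X)\le\lfloor d^2/4\rfloor+1$.*

The bound in (ii) is attained by the smooth curves of class $(d+1)H-\mathfrak f$ studied in [DF]. For every even $d\ge8$, the bound in (iii) is attained by curves that satisfy neither (i) nor (ii); see Proposition 6.1.

**Corollary C.** *Suppose that $d\le6$, or that $d=7$ and $g(X)\ne13$. Then $X$ has infinitely many points of degree at most $d$ over some finite extension of $k$ if and only if $X_{\bar k}$ is a cover of degree at most $d$ of $\mathbb P^1$ or of an elliptic curve, or is a DF curve of degree at most $d$.*

This equivalence fails for $d=8$, by Proposition 6.1. We do not settle the case $d=7$, $g=13$.

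### Method

As in [AH] and [KV], Faltings' theorem gives a family of divisors $D_t$ parametrized by an abelian variety $A$, and we count the conditions that one member imposes on the systems $|nD_t|$. We do the count on $A$, where it concerns linear relations among products of theta functions.

Slow growth of the number of conditions forces a three-term functional equation, of the kind studied in [BB]. We analyse it directly and recover $\operatorname{Sym}^2E$. For (c), we show that the space of divisors on $A$ is cut out by quadrics in a natural projective model, and then apply Halphen's bound.

## 2. Minimal families

For a divisor $Z\subset A\times Y$, write $L_t=\mathcal O(Z)|_{t\times Y}$. Write $D_t\subset Y$ and $Z_y\subset A$ for the fibres of $Z$ over $t\in A$ and $y\in Y$. Let $\operatorname{Div}_A$ be the scheme of effective divisors on $A$.

**Definition 2.1.** A *minimal family of degree $d\geq 1$* on a curve $Y/k$ consists of a nonzero abelian variety $A/k$ and a divisor $Z\subset A\times Y$, integral over $k$ and of degree $d$ over $A$, such that:

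* (M1) the map $t\mapsto L_t$ is injective on geometric points;
* (M2) the morphism $\iota:Y\to\operatorname{Div}_A$, $y\mapsto Z_y$, is birational onto its image.

By integrality and (M1), $Z$ contains no fibre $A\times y$. So the morphism in (M2) is defined, and $Z$ dominates $Y$.

We use Faltings' theorem [Fa]: a geometrically integral closed subvariety of an abelian variety over $k$ with a dense set of $k$-points is a translate of an abelian subvariety.

**Lemma 2.2.** *Let $\Sigma$ be an infinite set of closed points $P$ of $X$ with $h^0(P)=1$. There are a finite morphism $\phi:X\to Y$ and a minimal family $(A,Z)$ on $Y$ such that, for a dense set of $t\in A(k)$, the divisor $D_t$ is a closed point and $\phi^*D_t\in\Sigma$.*

*Proof.* By Riemann–Roch the degrees of the points of $\Sigma$ are bounded, so we may assume that they all equal $m$. Their classes are distinct $k$-points of $\operatorname{Pic}^m_X$. Let $A$ be a positive-dimensional component of the closure of these classes. By Faltings' theorem, $A$ becomes an abelian variety after a choice of origin.

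The Abel–Jacobi map is an isomorphism onto its image over the locus $h^0=1$. So there is a universal effective divisor over a dense open subset of $A$. Let $Z'\subset A\times X$ be its closure. A dense set of the $k$-fibres of $Z'\to A$ are integral, so $Z'$ is integral.

The divisor $Z'$ defines a nonconstant morphism $X\to\operatorname{Div}_A$. Let $Y$ be the normalization of the image, $\phi:X\to Y$ the induced map, and $Z\subset A\times Y$ the pullback of the universal divisor. Then (M2) holds. Since $Z'=(1\times\phi)^*Z$, the divisor $Z$ is integral, and $D_t$ is a closed point whenever $\phi^*D_t$ is one. Finally, $\phi^*L_t$ is the class $t\in \operatorname{Pic}^m_X$, which gives (M1). ∎

Sections 3–5 prove the following theorem.

**Theorem 2.3.** *Let $(A,Z)$ be a minimal family of degree $d$ on a curve $Y$ of genus $g$.*

*(a) $g\le d(d-1)/2+1$.*

*(b) If $g>\lfloor d^2/4\rfloor+1$, then $\dim A=1$ and $\deg Z_y=2$.*

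*(c) If $g>d^2/(2s)+100sd$ for an integer $s\geq 1$, then $\iota(Y)$ lies on a geometrically integral projective surface $S\subset\operatorname{Div}_A$ defined over $k$. The universal divisor induces ample classes $H_t$ on $S$ with $2\dim A-2\le H_t^2<s$.*

## 3. Theta functions and the first bound

Fix a minimal family and a point $a\in A(\mathbb C)$ that is generic over $k$. Put $D=D_a$. Since $Z$ is integral, $D$ consists of $d$ distinct points, permuted transitively by $\operatorname{Aut}(\mathbb C/k(a))$.

For $x\in D$, the pair $(a,x)$ is generic on $Z$, so $x$ is generic on $Y$. Hence the divisors $Z_x$, $x\in D$, are reduced. They contain $a$, they are algebraically equivalent, and by (M2) they are distinct. In particular none of them contains another.

Write $A(\mathbb C)=V/\Lambda$. By the Appell–Humbert theorem there are theta functions $\theta_x$ with divisors $Z_x$ such that

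$$\theta_x(t+\gamma)=\chi_x(\gamma)\,J(\gamma,t)\,\theta_x(t)\qquad(\gamma\in\Lambda). \tag{2}$$

Here each $\chi_x$ is a character, and $J$ does not depend on $x$.

For $n\ge1$, $c\in V$ and $\Gamma\subset D$, define

$$R_n(\Gamma,c)=\Big\{\lambda\in\mathbb C^\Gamma:\ \sum_{x\in\Gamma}\lambda_x\,\theta_x(t_1)\cdots\theta_x(t_n)=0\ \text{ whenever } \textstyle\sum t_i=c\Big\}.$$

The dimensions of these spaces are constant for general $c$, meaning for $c$ outside the preimage of a proper closed subset of $A$. Call $\Gamma$ *independent* if $R_n(\Gamma,c)=0$ for general $c$. This defines a matroid $M_n$ on $D$. Let $r_n$ be its rank. Clearly $r_1=1$.

Let $B_c=\{(t_i)\in A^n:\sum t_i=c\}$, with projections $p_i$. By (2), the products $\prod_i\theta_x(t_i)$ are sections of a single line bundle $\mathcal M$ on $B_c$, with divisors $\sum_i p_i^*Z_x$. So $M_n$ can be described algebraically in terms of these divisors. It is therefore invariant under $\operatorname{Aut}(\mathbb C/k(a))$.

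**Lemma 3.1.** *Every subset of $D$ with at most $n$ elements is independent in $M_n$.*

*Proof.* Let $|\Gamma|\le n$ and $x\in\Gamma$. For each $y\in\Gamma\setminus\{x\}$, choose a point of $V$ at which $\theta_y$ vanishes and $\theta_x$ does not. Complete these to a list $t_1,\dots,t_{n-1}$ of points at which $\theta_x\ne0$. For general $c$, the function $\theta_x$ is also nonzero at $t_n=c-\sum_{i<n}t_i$. Evaluating a relation $\lambda$ at $(t_1,\dots,t_n)$ gives $\lambda_x=0$. ∎

**Lemma 3.2.** $g\le1+\sum_{n\ge1}(d-r_n)$.

*Proof.* For $n\ge0$ put $L_{n,c}=L_c\otimes L_0^{\,n-1}$, and let $h_n$ be the value of $h^0(L_{n,c})$ for general $c$. By (M1), $h_0=0$. The map $t\mapsto L_t$ is a translate of a homomorphism. Hence $\bigotimes_iL_{t_i}\cong L_{n,c}$ for $(t_i)\in B_c$, and $L_{n,c}(-D)\cong L_{n-1,c-a}$.

By the seesaw principle, the divisor $\sum p_i^*Z$ on $B_c\times Y$ is defined by an element of $H^0(\mathcal M)\otimes H^0(L_{n,c})$. View this element as a linear map $H^0(L_{n,c})^\vee\to H^0(\mathcal M)$. It sends evaluation at $x\in D$ to a nonzero multiple of $\prod_i\theta_x(t_i)$. So $D$ imposes at least $r_n$ conditions on $H^0(L_{n,c})$, and

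$$h_n-h_{n-1}\ge r_n.$$

Sum over $n\le N$ and use $h_N=Nd+1-g$ for large $N$. ∎

Lemma 3.1 gives $r_n\ge\min(n,d)$. Lemma 3.2 then gives $g\le1+d(d-1)/2$. This proves Theorem 2.3(a).

## 4. Slow growth forces a DF curve

We use three standard facts about matroids [Ox]. A *circuit* is a minimal dependent set.

* The relation "$x=y$, or $x$ and $y$ lie in a common circuit" is an equivalence relation. Its classes are the *components*, and the matroid is *connected* if there is only one.
* The rank is the sum of the ranks of the components.
* (Elimination.) If $C,C'$ are circuits, $x\in C\cap C'$ and $y\in C'\setminus C$, then some circuit contained in $(C\cup C')\setminus\{x\}$ contains $y$.

**Proposition 4.1.** *Suppose that $g\ge2$. Suppose that for some $n\ge2$ the matroid $M_n$ is connected and $r_n\le r_{n-1}+1$. Then $\dim A=1$ and $\deg Z_y=2$.*

We keep these hypotheses through the proof of the proposition. By Theorem 2.3(a) we have $d\ge2$. By Lemma 3.1 every circuit of $M_n$ has at least three elements.

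For a circuit $\Gamma$, let $Z_\Gamma=\min_{x\in\Gamma}Z_x$ be the common part of the divisors $Z_x$. For $x\in\Gamma$ put $\Delta_x=Z_x-Z_\Gamma$. These divisors are reduced, nonzero and distinct.

**Lemma 4.2.** *Let $\Gamma$ be a circuit of $M_n$. No two of the $\Delta_x$, $x\in\Gamma$, have a common component. Moreover, one of the following holds.*

*(I) The divisors $Z_x$, $x\in\Gamma$, are linearly equivalent.*

*(II) The divisors $\Delta_x$, $x\in\Gamma$, are pairwise disjoint, and each is a coset of a closed subgroup of $A$.*

*Proof. Step 1: a pencil.* For general $w$, the space $R_n(\Gamma,w)$ is spanned by one vector $(\lambda_x(w))$, all of whose entries are nonzero. Normalize one entry to be $1$. By Cramer's rule the $\lambda_x$ are meromorphic on $V$.

By (2) and uniqueness, the vector $(\chi_x(\gamma)\lambda_x(w+\gamma))_x$ is a constant multiple of $(\lambda_x(w))_x$. So the divisors of the $\lambda_x$ descend to algebraically trivial divisors on $A$. Put

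$$\Phi_x=\operatorname{div}\lambda_x-\min_{y\in\Gamma}\operatorname{div}\lambda_y .$$

The $\Phi_x$ are effective and algebraically equivalent. Hence they are all zero or all nonzero.

For general $(c,t)$, coordinatewise multiplication by $(\theta_x(t))_x$ is an injection

$$R_n(D,c+t)\longrightarrow R_{n-1}(D,c).$$

It preserves supports, and its cokernel has dimension $r_n-r_{n-1}\le1$. Restricting to vectors supported on $\Gamma$ gives $\dim R_{n-1}(\Gamma,c)\le2$.

Fix a general $c$ and put

$$f_x(t)=\theta_x(t)\lambda_x(c+t)\qquad(x\in\Gamma).$$

The vector $(f_x(t))_x$ lies in $R_{n-1}(\Gamma,c)$ for general $t$. So the functions $f_x$ span a space of dimension at most $2$. Their ratios are $\Lambda$-periodic.

Let $\tau_c$ be translation by $c$. Since $c$ is general, no $\Delta_x$ shares a component with any $\tau_c^*\Phi_y$. After removing their common part, the divisors of the $f_x$ are therefore

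$$\Delta_x+\tau_c^*\Phi_x .$$

These are distinct members of a pencil without fixed components, so no two share a component. Thus no two $\Delta_x$ share a component, and no two $\Phi_x$ do.

If the $\Phi_x$ are zero, then (I) holds. Assume from now on that they are nonzero.

*Step 2: a functional equation.* Choose any three elements of $\Gamma$ and label them $1,2,3$. Any two of $f_1,f_2,f_3$ are linearly independent. So for general $c$ there is a unique relation

$$\sum_{i=1}^3\theta_i(t)\,\mu_i(c)\,\lambda_i(c+t)=0,\qquad\mu_3=1, \tag{3}$$

and $\mu_1\mu_2\ne0$. As before, the $\mu_i$ are meromorphic and their divisors descend to $A$. Put $\Psi_i=\operatorname{div}\mu_i-\min_j\operatorname{div}\mu_j$.

Regard (3) as an identity in $(t,c)$. Divisors pulled back by two different maps among $t$, $c$, $c+t$ share no component. Divide (3) locally by the common factor of its terms. We obtain three holomorphic functions with sum zero, and the $i$-th vanishes exactly where

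$$t\in\Delta_i\quad\text{or}\quad c\in\Psi_i\quad\text{or}\quad c+t\in\Phi_i .$$

Wherever two of the functions vanish, so does the third. In particular no two $\Psi_i$ share a component.

*Step 3: cosets.* Let $\{i,j\}=\{1,2\}$, and consider the closed sets

$$N_1=\operatorname{Supp}\Delta_i,\qquad N_2=\operatorname{Supp}\Psi_j,\qquad N_3=-\operatorname{Supp}\Phi_3.$$

We claim that if $u_1+u_2+u_3=0$ and two of the conditions $u_l\in N_l$ hold, then so does the third.

Suppose that $u_1\in N_1$ and $u_2\in N_2$. By density we may assume that $u_1\notin\Delta_3$ and $u_2\notin\Psi_3$. At $(t,c)=(u_1,u_2)$ the $i$-th and $j$-th functions vanish. So the third vanishes, which forces $u_1+u_2\in\Phi_3$. The other two cases are the same, with the roles of $t$, $c$ and $-c-t$ permuted. This proves the claim.

Applying the claim twice shows that $N_3$ is stable under translation by $N_1-N_1$, and that $N_1$ is stable under translation by $N_3-N_3$. Both sets are nonempty. Let $G$ be the stabilizer of $N_3$, a closed subgroup. Then

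$$N_1-N_1\subset G\subset N_3-N_3,$$

so $N_1$ is a coset of $G$.

The group $G$ does not depend on $i$. Thus $\Delta_1$ and $\Delta_2$ are distinct cosets of $G$, and so they are disjoint. The three elements were arbitrary, so (II) holds. ∎

**Lemma 4.3.** *A prime divisor $W$ contained in two of the $Z_x$, $x\in D$, is contained in all of them.*

*Proof.* Let $T=\{x\in D:W\subset Z_x\}$. By Lemma 4.2, a circuit that contains two elements of $T$ is contained in $T$.

Suppose that $x,y\in T$ are distinct and that $z\in D\setminus T$. Choose circuits $C\supset\{x,z\}$ and $C'\supset\{x,y\}$. Then $C\cap T=\{x\}$ and $C'\subset T$.

Eliminating $x$ gives a circuit $C''\subset(C\cup C')\setminus\{x\}$ containing $y$. It is not a proper subset of $C'$, so it contains some $w\in C\setminus T$. Hence $C''\cap T=\{y\}$ and $C''\subset C\cup\{y\}$.

Eliminating $w$ from $C$ and $C''$ gives a circuit in $(C\cup\{y\})\setminus\{w\}$ containing $x$. It is not a proper subset of $C$, so it contains $y$. It therefore lies in $T$ and equals $\{x,y\}$. But circuits have at least three elements. ∎

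*Proof of Proposition 4.1.* We first make an observation.

> $(*)$ If $\dim A=1$ and $x\in D$, then the differences of points of $Z_x$ are not all torsion.

Otherwise $Z_x$ is the translate by $a$ of a divisor defined over $\bar k$. By (M2), $\bar k(x)\subset\bar k(a)$. Then $A_{\bar k}$ dominates $Y_{\bar k}$, contrary to $g\ge2$.

Suppose that every circuit satisfies (I). The morphism $\psi:Y\to\operatorname{Pic}_A$, $y\mapsto[Z_y]$, is nonconstant by (M1) and the seesaw principle. Since $M_n$ is connected, $\psi$ takes a single value on $D$, and this value is rational over $k(a)$. It defines a rational map $\rho:A\dashrightarrow\operatorname{Pic}_A$, necessarily a morphism, with

$$\rho(t)=\psi(y)\qquad\text{for all }(t,y)\in Z.$$

As $t$ runs over a fibre of $\rho$, the divisors $D_t$ are supported on one finite fibre of $\psi$. So $\rho$ is finite by (M1). Its image lies in the curve $\psi(Y)$, so $\dim A=1$. Now $Z_x$ lies in a fibre of $\rho$, which is a coset of a finite group. This contradicts $(*)$.

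So some circuit $\Gamma$ satisfies (II). The point $a$ lies on every $Z_x$ and the $\Delta_x$ are disjoint, so $a\in Z_\Gamma$. By Lemma 4.3, $Z_\Gamma\subset Z_z$ for every $z\in D$. In other words, $D\subset D_b$ for every $b\in Z_\Gamma$.

Let $U\ni a$ be the open subset of $A$ over which $Z$ is finite. For $b\in Z_\Gamma\cap U$, comparing degrees gives $D_b=D$, and so $b=a$ by (M1). Thus $a$ is an isolated point of the divisor $Z_\Gamma$, and $\dim A=1$. It follows that $U=A$ and $Z_\Gamma=\{a\}$.

Fix $x\in\Gamma$. By (II), the differences of points of $Z_x\setminus\{a\}$ are torsion. Since $Z$ is an integral curve over $k$, the group $\operatorname{Aut}(\mathbb C/k(x))$ acts transitively on $Z_x$. So the same holds for $Z_x\setminus\{b\}$, for every $b\in Z_x$. If $\deg Z_x\ge3$, then all differences of points of $Z_x$ are torsion, contradicting $(*)$. As $\Delta_x\neq0$, we conclude that $\deg Z_x=2$. ∎

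*Proof of Theorem 2.3(b).* We have $g\ge2$. Suppose that the conclusion of (b) fails. We show by induction that

$$r_n\ge\min(d,2n-1).$$

This holds for $n=1$, so let $n\ge2$. If $M_n$ is connected, Proposition 4.1 gives $r_n\ge r_{n-1}+2$. If $M_n$ has $m\ge2$ components, then each has $d/m$ elements by transitivity, and Lemma 3.1 gives

$$r_n\ge m\min(n,d/m)\ge\min(2n,d).$$

This completes the induction. Lemma 3.2 now gives

$$g\le1+\sum_{n\ge1}\max(0,d-2n+1)=1+\lfloor d^2/4\rfloor,$$

a contradiction. ∎

## 5. Constructing the surface

We work over $\mathbb C$ until the descent step in §5.3.

### 5.1. Quadratic equations for the space of divisors

Let $\mathbf P\subset\operatorname{Div}_A$ be the projective scheme of divisors algebraically equivalent to the $Z_y$. It is defined over $k$. Let $\mathcal H\subset A\times\mathbf P$ be the universal divisor, and put $H_t=\mathcal O(\mathcal H)|_{t\times\mathbf P}$.

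Let $B=\{(t_i)\in A^4:\sum t_i=0\}$. As in Section 3, the divisors $\sum p_i^*\Delta$, for $\Delta\in\mathbf P$, lie in one linear system $|\mathcal M|$ on $B$. This gives an injective morphism

$$j:\mathbf P\to|\mathcal M|=\mathbb P^N.$$

The universal divisor on $B\times|\mathcal M|$ pulls back to $\sum p_i^*\mathcal H$, so $j^*\mathcal O(1)=H_0^{\otimes4}$. In particular the $H_t$ are ample.

**Lemma 5.1.** *The set $j(\mathbf P)$ is an intersection of hyperplanes and quadrics.*

*Proof.* Regard sections of $\mathcal M$ as holomorphic functions $\xi$ on $\{(t_i)\in V^4:\sum t_i=0\}$. The points of $j(\mathbf P)$ are represented by products $\theta(t_1)\theta(t_2)\theta(t_3)\theta(t_4)$. Such a function is symmetric, and it satisfies

$$\xi(\mathbf t)\,\xi(\mathbf t+\mathbf u+\mathbf v)=\xi(\mathbf t+\mathbf u)\,\xi(\mathbf t+\mathbf v) \tag{4}$$

for all $\mathbf t$, $\mathbf u=(u,-u,0,0)$ and $\mathbf v=(0,0,v,-v)$. These are linear and quadratic conditions on $\xi$.

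Conversely, let $\xi\ne0$ satisfy these conditions. Let $B_{il}\subset B$ be the subgroup on which all coordinates other than $t_i,t_l$ vanish. If $\xi(\mathbf t)=0$, then (4) shows that $\xi$ vanishes on $\mathbf t+B_{12}$ or on $\mathbf t+B_{34}$. Apply this at general points of a component $W$ of $\operatorname{div}\xi$. It shows that $W$ is stable under $B_{12}$ or $B_{34}$. By symmetry of $\xi$, it is also stable under $B_{13}$ or $B_{24}$, and under $B_{14}$ or $B_{23}$.

The three resulting pairs of indices form a star or a triangle. In the first case the three subgroups generate $B$, which is impossible. In the second they generate some $\ker p_i$, so $W$ is a pullback by $p_i$.

By symmetry, $\operatorname{div}\xi=\sum p_i^*\Delta$ for a single effective divisor $\Delta$. Restricting $\mathcal M$ to $B_{12}$ gives $2\Delta\equiv2Z_y$. Since $\operatorname{NS}(A)$ is torsion free, $\Delta\in\mathbf P$. ∎

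### 5.2. Halphen's bound in any dimension

We use the following theorem of Halphen, Gruson–Peskine and Harris ([GP], [Ha]; see also [MS]). If an integral, possibly singular, curve in $\mathbb P^3$ of degree $\delta>\sigma(\sigma-1)$ lies on no surface of degree less than $\sigma$, then its arithmetic genus is at most

$$\pi(\delta,\sigma)=\frac{\delta^2}{2\sigma}+\frac{\delta(\sigma-4)}2+1 .$$

We need a version that does not depend on the ambient dimension. For the use of general projections in this context, compare [CC].

**Lemma 5.2.** *Let $\sigma\ge2$. Let $C\subset\mathbb P^N$ be an integral curve of degree $\delta\ge3\sigma^2$ and geometric genus greater than $\pi(\delta,\sigma)$. Then $C$ lies on an integral surface of degree less than $\sigma$.*

*Proof.* We may assume $N\ge3$. Let $K=\mathbb C(u_{il})$, where the $u_{il}$ are indeterminates, and put $\ell_i=\sum_lu_{il}x_l$ for $0\le i\le3$. The generic projection $\ell$ maps $C_K$ birationally onto a curve $C'\subset\mathbb P^3_K$ of degree $\delta$.

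Let $F\in K[z_0,\dots,z_3]$ be a nonzero form of least degree $e$ vanishing on $C'$. Then $F$ is absolutely irreducible, and $e<\sigma$ by Halphen's bound. We may assume that $F_0=\partial F/\partial z_0$ is nonzero. By minimality it does not vanish on $C'$.

The prime ideal $I\subset K[x]$ of $C_K$ is stable under all the derivations $\partial/\partial u_{il}$. Put $G_l=\partial F/\partial u_{0l}$, a form of degree $e$ in $z$. Differentiating $F(\ell)\in I$ shows that $I$ contains

$$F(\ell)\qquad\text{and}\qquad x_lF_0(\ell)+G_l(\ell)\quad(0\le l\le N). \tag{5}$$

Define a graded homomorphism

$$\eta:K[x]\to(K[z]/F)[1/F_0],\qquad x_l\mapsto-G_l/F_0,$$

and let $\mathfrak p$ be its kernel, a homogeneous prime ideal.

*Claim.* Let $\Omega(x,z)$ be a form of total degree at most $e$, and of degree at most $2$ in $x$. If $\Omega(x,\ell)\in I$, then $\Omega(\eta(x),z)=0$.

Indeed, $F_0^2\,\Omega(-G/F_0,z)$ is a form in $z$ of degree at most $3e-2$. It vanishes on $C'$ by (5). Since $e(3e-2)<\delta$, Bézout's theorem shows that it is divisible by $F$. This proves the claim.

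Taking $\Omega=z_i-\ell_i(x)$ gives $\eta(\ell_i)=z_i$. Put $f=F_0(\ell)$. The quotient of $K[x][1/f]$ by the elements (5) is generated by the $\ell_i$ and $1/f$, and $F(\ell)=0$ holds in it. So $\eta$ maps this quotient isomorphically onto $(K[z]/F)[1/F_0]$.

It follows that the elements (5) generate $\mathfrak p[1/f]$. Since $f\notin I$, we get $\mathfrak p\subset I$. Thus $\mathfrak p$ defines a surface containing $C_K$, which $\ell$ maps birationally onto $\{F=0\}$.

The derivative of any element of (5) with respect to any $u_{il}$ lies in $I$ and has the shape required in the claim. So it lies in $\mathfrak p$. Hence $\mathfrak p[1/f]$, and with it $\mathfrak p$, is stable under all these derivations.

Consider the reduced echelon basis of a graded piece of $\mathfrak p$. The derivatives of its vectors lie in that piece and have zero pivot entries, so they vanish. The basis therefore has coefficients in $\mathbb C$, and the surface is defined over $\mathbb C$. Consequently $\ell$ is a generic projection for this surface too. It has no base point there, so the surface has degree $e$. ∎

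### 5.3. Proof of Theorem 2.3(c)

*Existence.* Suppose first that

$$192s^2\le d,\qquad g>\frac{d^2}{2s}+32sd. \tag{6}$$

The curve $C=j(\iota(Y))$ has degree $4d$ and geometric genus $g$. We have $4d\ge3(16s)^2$ and

$$\pi(4d,16s)=\frac{d^2}{2s}+32sd-8d+1<g.$$

By Lemma 5.2, $C$ lies on an integral surface $S'$ of degree less than $16s$. Since $4d>32s$, every hyperplane or quadric containing $C$ contains $S'$. By Lemma 5.1, $S'=j(S)$ for an integral surface $S\subset\mathbf P$ containing $\iota(Y)$. On $S$ we have $16H_t^2=\deg S'<16s$.

There is only one such $S$. Otherwise $C$ would be a component of the intersection of two surfaces of degree less than $16s$, and Bézout's inequality would give $4d<256s^2$. So $S$ is invariant under $\operatorname{Aut}(\mathbb C/k)$, and it descends to $k$.

It remains to treat the case $192s^2>d$. The hypothesis of (c) gives $g>\sqrt{200}\,d^{3/2}$, so $d>800$ by part (a). Put $s_0=\lfloor\sqrt{d/192}\rfloor$. Then $2\le s_0<s$ and $s_0\ge\frac23\sqrt{d/192}$. Therefore

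$$\frac{d^2}{2s_0}+32s_0d<13\,d^{3/2}<g,$$

and (6) holds with $s_0$ in place of $s$.

*The lower bound on $H_t^2$.* Let $\tilde S\to S_{\mathbb C}$ be a resolution. The map $A\to\operatorname{Pic}\tilde S$, $t\mapsto H_t$, has finite fibres. This follows from (M1), by restricting to a curve in $\tilde S$ that dominates $\iota(Y)$.

For general $t$, the divisor $\mathcal H$ induces an effective divisor $C_t$ on $\tilde S$. It is nef and big, hence connected. No point lies on all the $C_t$, because the points of $S$ are divisors on $A$. So the distinct components $C_1,\dots,C_m$ of a general $C_t$ all move, and they are nef.

After a generically finite base change, let $q_i$ be the dimension of the locus traced by the class of $C_i$ in $\operatorname{Pic}\tilde S$. Then $\sum q_i\ge\dim A$.

We claim that $C_i^2\ge2q_i-2$. We may assume $q_i\ge2$. The tangent space to the Hilbert scheme gives $h^0(\mathcal O_{C_i}(C_i))\ge q_i$, so $C_i^2>0$. Kawamata–Viehweg vanishing then gives $p_a(C_i)\ge h^1(\mathcal O_{\tilde S})\ge q_i$. The claim follows from Clifford's theorem for integral curves if $\mathcal O_{C_i}(C_i)$ is special, and from Riemann–Roch otherwise.

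By nefness of the components and connectedness,

$$H_t^2\ge\sum_iC_i^2+2(m-1)\ge2\dim A-2. \qquad ∎$$

## 6. Arithmetic consequences

*Proof of Theorem A.* Suppose that $h^0(P)\ge2$. Since $P$ is a closed point, any nonconstant function in $H^0(P)$ has polar divisor exactly $P$. The theorem then holds for $P$ with $Y=\mathbb P^1$ and $Q=\infty$.

So every point for which the theorem fails has $h^0=1$. If there were infinitely many, Lemma 2.2 would show that some of them have the form $\phi^*D_t$, with $D_t$ a closed point in a minimal family and $A(k)$ dense. Theorem 2.3 gives (a), (b) and (c) for these points, which is a contradiction. For (b), note that the effective divisors of degree $2$ on $E=A$ form $\operatorname{Sym}^2E$, and that $D_t=\iota^*H_t$. ∎

*Proof of Corollary B.* If some point of degree $d$ has $h^0\ge2$, then $X$ has a map of degree $d$ to $\mathbb P^1$. So (i) holds, or $d=1$ and (iii) holds.

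Otherwise apply Lemma 2.2 to the set of points of degree $d$. It gives $\min\delta(Y/k)\le d/\deg\phi$, and pulling back points gives the opposite inequality. If $\deg\phi\ge2$, this is (i). If $\deg\phi=1$, then Theorem 2.3(a) and (b) give (ii) or (iii). ∎

*Proof of Corollary C.* Each of the listed curves has infinitely many points of degree at most $d$ over a suitable number field.

Conversely, enlarge $k$ and choose a point $P=\phi^*Q$ of degree at most $d$ as in Theorem A. Put $d'=\deg Q$. If $d'=1$, then $g(Y)\le1$ and we are done. So let $d'\ge2$. Recall that a curve of genus at most $2n-2$ has gonality at most $n$ over $\bar k$.

If $\deg\phi\ge2$, then $d'\in\{2,3\}$, and (a) gives $g(Y)\le2d'-2$. So $X_{\bar k}$ has gonality at most $d'\deg\phi\le d$.

If $\deg\phi=1$, then by (b) either $X$ is a DF curve of degree $d'$, or $g(X)\le\lfloor d^2/4\rfloor+1$. For $d=2,\dots,7$ this bound equals $2,3,5,7,10,13$. Under our hypotheses it gives $g(X)\le2d-2$, so the gonality is at most $d$. ∎

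Finally, examples of Debarre and Fahlaoui on abelian surfaces show that the threshold $\lfloor d^2/4\rfloor+1$ is sharp.

**Proposition 6.1.** *For every even $d\ge8$ there is a curve $X$ over a number field $k$ with $\min\delta(X/k)=d$ and $g(X)=d^2/4+1$, such that $X_{\bar k}$ has no map of degree between $2$ and $d$ to any curve and is not a DF curve of degree at most $d$.*

*Proof.* Write $d=2m$. Let $(J,\Theta)$ be a very general principally polarized abelian surface, and let $X\in|m\Theta|$ be very general. Then $g(X)=m^2+1$. By [DF, Proposition 5.15], $X$ has gonality greater than $2m$ and has no map of degree at least $2$ onto a curve of positive genus.

Consider the pairs $(J,X)$ for which $X$ is smooth, has gonality greater than $d$, and has no map of degree between $2$ and $2d$ onto a curve of positive genus. These conditions are constructible and defined over $\bar{\mathbb Q}$. Since such a pair exists over $\mathbb C$, one exists over a number field $k$. By (1), $X_{\bar k}$ is not a DF curve of degree at most $d$.

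Enlarge $k$ so that $\Theta$ is defined over $k$ and $J(k)$ is dense. The translates of $\Theta$ cut out infinitely many divisors of degree $d$ on $X$, so $d'=\min\delta(X/k)\le d$. Cases (i) and (ii) of Corollary B are excluded. Hence $m^2+1\le\lfloor d'^2/4\rfloor+1$, and $d'=d$. ∎
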